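\documentclass[9pt,technote]{IEEEtran}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\U}{{\cal U}}
\newcommand{\Lg}{{\cal L}}
\newcommand{\G}{{\cal G}}
\newcommand{\F}{{\cal F}}
\newcommand{\ii}{{\mathrm i}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{\Large On the Periodicity of Optimal Inputs in\\ Finite-Alphabet Linear Quadratic Control}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper asks whether the long-run average quadratic cost of a stable linear plant with finitely many input values is minimized exactly by a periodic input. It is proved that the answer is yes for Lebesgue almost every cost and plant whose dominant poles form a complex pair, in every state and input dimension. The underlying theorem concerns one-dimensional spin chains: for an arbitrary exponentially decaying interaction, and almost every damped oscillatory pair coupling of longer range added to it, there are finitely many ergodic ground states and all of them are periodic. This establishes the Hunt--Ott conjecture for these explicit finite-parameter families, without any convexity, twist or weak-coupling hypothesis.
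\end{abstract}

\section{Introduction}

In the finite-alphabet linear quadratic problem, one chooses inputs from a finite set so as to minimize the average quadratic cost of a stable linear plant. The problem governs the steady state of switched power converters, where controllers are designed around the best limit cycle of a prescribed period~\cite{XDL,XL}. It is also the ground state problem of a spin chain with exponentially decaying pair couplings. A stable plant forgets its past exponentially fast, so repeating a long block of a good input loses little; the same closing argument gives nearly optimal periodic schedules for Kalman filters~\cite{ZZHAT}. Exact optimality of a finite period is a different matter, and it can fail. Hunt and Ott~\cite{HO} conjectured that in typical finite-parameter families of ergodic optimization problems it fails only on a set of measure zero.

Earlier results on exact periodicity fall into three groups: (i) results based on an ordering of the optimal sequences, which cover convex repulsive couplings~\cite{Hub,BB,Aub}, certain nearly convex ones~\cite{JM}, the cosine family over the doubling map~\cite{Bou} and hyperbolic twist maps~\cite{SX}; (ii) results based on reflection positivity~\cite{GLL}; and (iii) results on typical members of infinite-dimensional spaces of cost functions~\cite{Con,BZ,GSZ,HKL}.

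The first two groups need a sign structure that a resonant plant destroys, because its couplings change sign infinitely often. The third group is the closest to our work. Gao, Shen and Zhang~\cite{GSZ} proved the conjecture for generic smooth families over analytic expanding circle maps. Hao, Koval and Li~\cite{HKL} proved that periodic optimization is prevalent among all Lipschitz functions on a subshift of finite type. Both proofs draw on infinitely many independent perturbations, and neither theorem applies to a family that is prescribed in advance. A plant of given order has finitely many parameters. Moreover, its quadratic cost depends only on the mean and autocorrelation of the input, so different inputs can have the same cost for every parameter value.

This paper solves the problem for plants with a dominant complex pole pair. We prove that for almost every amplitude, phase, decay rate and frequency of the dominant mode, every optimal stationary input is periodic. The rest of the cost may be any interaction of faster decay. To our knowledge, this is the first such result for couplings of infinite range that change sign infinitely often. The proof shows that an aperiodic optimum would be so rigid that its words could not change with the frequency over a long range of lengths, whereas optimality forces them to change. The case of a real dominant pole is not settled here.

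Section~\ref{sec:prob} states the problem. Section~\ref{sec:exch} derives an exchange inequality and shows that it is almost always strict. Section~\ref{sec:main} uses it to prove the periodicity theorem, and Section~\ref{sec:con} concludes.

\textbf{Notation:} The input set $\U\subset\Z^\nu$ has $k\ge2$ elements, and $T$ is the shift on $\U^\Z$, $(Tu)_t=u_{t+1}$. Intervals of time are intervals of integers. The reversal of a word $a$ is $\bar a$. For a subshift $K$, $\Lg_j(K)$ is the set of its words of length $j$ and $\Lg(K)$ is the set of all its words. We write $\log^jN$ for $(\log N)^j$.

\section{Problem Formulation}\label{sec:prob}

Let $A\in\R^{d\times d}$ have all its eigenvalues in the open unit disc, and consider
\begin{equation}\label{eq:plant}
x(t+1)=Ax(t)+Bu(t),\qquad u(t)\in\U .
\end{equation}
The aim is to minimize $\limsup_N\frac1N\sum_{t<N}\varphi(x(t),u(t))$, where $Q$ and $W$ are symmetric and
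\begin{equation}\label{eq:stage}
\varphi(x,u)=x^TQx+2u^TSx+u^TWu+q_x^Tx+q_u^Tu .
\end{equation}
Eliminating the state, as in the proof of Corollary~\ref{cor:lq}, leads to a stage cost on $\U^\Z$ of the form
\begin{equation}\label{eq:f}
f(u)=f_0(u)+\sum_{j\ge0}\re\big(\gamma\lambda^j\,\alpha^Tu_0\,u_{-j}^T\beta\big).
\end{equation}
The series comes from the dominant poles $\lambda=re^{\ii\omega}$ and $\bar\lambda$, and $\gamma\in\C$ is its amplitude. The function $f_0$ and the vectors $\alpha,\beta\in\C^\nu$ are fixed and satisfy the following conditions.

\begin{assumption}\label{ass}
There are $C_0,\kappa>0$ and $\rho\in(0,1)$ such that
\begin{enumerate}
\item $|f_0(u)-f_0(u')|\le C_0\rho^n$ whenever $n\ge0$ and $u,u'$ agree on $(-n,0]$;
\item $|\alpha^TY\beta|\ge(1+\|Y\|)^{-\kappa}$ for all nonzero $Y\in\Z^{\nu\times\nu}$.
\end{enumerate}
\end{assumption}

\begin{rem}\label{rem:dio}
For scalar inputs one takes $\alpha=\beta=1$. In general the second condition holds for almost every $(\alpha,\beta)$, by the Borel--Cantelli lemma. It makes $\alpha^T$ and $\beta^T$ injective on $\U$.
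\end{rem}

Let $J^*$ be the minimum of $\int f\,d\mu$ over the $T$-invariant probability measures, and call a minimizer \emph{optimal}. The autocorrelation of $\mu$ is $R(j)=\int u_ju_0^Td\mu$. For a periodic sequence $z$, we write $J(z)$ for its mean cost and $R_z$ for its autocorrelation. The series in~\eqref{eq:f} has mean $\re(\gamma\sum_j\lambda^j\alpha^TR(j)\beta)$.

\begin{example}
(Aperiodic Optimum) Let $\U=\{0,1\}$, $f_0(u)=-\theta u_0$, $\gamma>0$ and $\lambda\in(0,1)$. The couplings are then positive and convex. The optimal inputs are the most evenly spaced ones, and their density runs through all of $[0,1]$ as $\theta$ varies~\cite{Hub,BB,Aub}. When the density is irrational, no periodic input is optimal.
\end{example}

Thus some parameters must be excluded, and the question is the following.

\begin{problem}\label{pro}
Decide whether, for Lebesgue almost every $(\gamma,\lambda)$ with $\rho<|\lambda|<1$, every ergodic optimal measure is carried by a periodic orbit.
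\end{problem}

It suffices to consider a compact set $\Pi$ of parameters given by $\rho<r_-\le r\le r_+<1$, a bound on $|\gamma|$, and arbitrary $\omega$. We discard $\gamma=0$. The constants $C,c>0$ depend only on $\Pi$, $\U$ and the data of Assumption~\ref{ass}. The meaning of ``large'' may also depend on the parameter and the measure being considered.

\section{The Exchange Inequality and Its Nondegeneracy}\label{sec:exch}

We begin with the standard sub-action of ergodic optimization~\cite{CLT}.

\begin{lem}\label{lem:slack}
There is a function $V$ such that
\[
g:=f-J^*+V\circ T^{-1}-V\ge0,
\]
and such that $V$ and $g$ vary by at most $Cr^n$ among sequences that agree on $(-n,0]$. An invariant measure is optimal if and only if it is carried by the subshift $Z=\{u:g(T^tu)=0\ \forall t\}$.
\end{lem}
\begin{IEEEproof}
The function $f$ satisfies the stated variation bound. Let $V(u)$ be the supremum of $\sum_{t=1}^n(J^*-f(T^tv))$ over all $n\ge0$ and all $v$ that agree with $u$ on $(-\infty,0]$. Replacing $v$ by the periodic repetition of $v_1\cdots v_n$ changes the sum by at most $C$ and makes it nonpositive. Hence $0\le V\le C$. Using the same continuations for two sequences gives the variation bound. Continuations that start with $u_0$ give $V(T^{-1}u)\ge J^*-f(u)+V(u)$. Finally, $\int g\,d\mu=\int f\,d\mu-J^*$.
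\end{IEEEproof}

For a word $b=b_0b_1\cdots$ put $P^\alpha_b=\sum_j\lambda^j\alpha^Tb_j$, and define $P^\beta_b$ likewise. For words $a,a',b,b'$ of the same length, called \emph{arms}, put
\[
X_\ell=\re\Big(\gamma e^{\ii(\ell+1)\omega}\big(P^\beta_{\bar a}-P^\beta_{\bar a'}\big)\big(P^\alpha_b-P^\alpha_{b'}\big)\Big).
\]
The four words $awb$, $awb'$, $a'wb$, $a'wb'$ form a \emph{rectangle} with middle $w$. The next lemma plays the role of the non-crossing principles in~\cite{Aub,BR}.

\begin{lem}\label{lem:exch}
(Exchange Inequality) Let the arms have length $m$ and let $w$ have length $\ell$. If $awb$ and $a'wb'$ occur in sequences along whose orbits $g\le\delta$, then
\begin{equation}\label{eq:exch}
X_\ell\le C\big(r^m+(\rho/r)^\ell+m\delta r^{-\ell}\big).
\end{equation}
If the whole rectangle occurs in such sequences, the bound holds for $|X_\ell|$.
\end{lem}
\begin{IEEEproof}
Let $u,u'$ be the two sequences, with $w$ placed on $[0,\ell)$. Let $v,v'$ be obtained from them by exchanging the letters at times $t\ge\ell$. Since $g\ge0$,
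\[
\sum_{t=\ell}^{\ell+m-1}\big[g(T^tu)+g(T^tu')-g(T^tv)-g(T^tv')\big]\le2m\delta .
\]
The terms in $V$ telescope. They cancel at time $\ell-1$ and leave $O(r^{\ell+m})$ at time $\ell+m-1$. The terms in $f_0$ total $O(\rho^\ell)$. The pair terms give the sum of
\[
\re\big(\gamma\lambda^{t-t'}\alpha^T(u_t-u'_t)(u_{t'}-u'_{t'})^T\beta\big)
\]
over $t'<0$ and $\ell\le t<\ell+m$, which is $r^{\ell+1}X_\ell+O(r^{\ell+m})$. This proves~\eqref{eq:exch}. Interchanging $b$ and $b'$ reverses the sign of $X_\ell$.
\end{IEEEproof}

Rectangles thus force $X_\ell$ to be small. To exclude this we use a classical estimate, as in the theory of self-similar measures~\cite{Hoc}.

\begin{lem}\label{lem:small}
Let $\psi(r)=\sum_j\psi_jr^j$, where $|\psi_0|\ge1$, $|\psi_j|\le\Lambda(j+1)$ and $\Lambda\ge2$. For $0<\epsilon\le1$, the set $\{r\in[0,r_+]:|\psi(r)|\le\epsilon\}$ has measure at most $C\epsilon^{c/\log\Lambda}$.
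\end{lem}
\begin{IEEEproof}
By Jensen's formula, $\psi$ has $n\le C\log\Lambda$ zeros $z_i$ in the disc of radius $(1+r_+)/2$. Dividing by their Blaschke product and applying Harnack's inequality gives $|\psi(r)|\ge\Lambda^{-C}\prod_i|r-z_i|$ on $[0,r_+]$. By Cartan's lemma~\cite{Lev}, a monic polynomial of degree $n\ge1$ has modulus at most $t$ on a subset of $\R$ of measure at most $Ct^{1/n}$. Take $t=\Lambda^C\epsilon$; the claim is trivial if $t\ge1$.
\end{IEEEproof}

\begin{lem}\label{lem:strip}
For almost every $\lambda$ and every $\eta>0$ there is $C_1>0$ with the following property. For large $n$, every strip in $\C$ of width $e^{-C_1n}$ contains $P^\alpha_w$ for at most $e^{\eta n}$ words $w\in\U^n$. The same holds for $P^\beta_w$.
\end{lem}
\begin{IEEEproof}
It is enough to treat one $\eta$. Fix $\omega$ such that $\im(\xi'\bar\xi e^{\ii j\omega})\ne0$ for all $j\ge1$ and all nonzero differences $\xi,\xi'$ of elements of $\alpha^T\U$. This excludes countably many $\omega$.

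The prefix tree of a set of more than $e^{\eta n}$ words has a path with more than $\eta n/\log k$ branching nodes. For large $n$, two of them lie at depths $j$ and $j+i$, where $1\le i\le\lceil2\eta^{-1}\log k\rceil$. Let $w$ follow the path, and let $w',w''$ leave it at these two nodes. Then
\[
\im\Big((P^\alpha_{w''}-P^\alpha_w)\overline{(P^\alpha_{w'}-P^\alpha_w)}\Big)=r^{2j+i}\psi(r).
\]
Here $|\psi_l|\le C(l+1)$, and $|\psi_0|$ has a positive lower bound depending only on $\omega$ and $\eta$. If the three points lie in one strip, then $|\psi(r)|\le Ce^{-C_1n}r_-^{-2n}$. For large $C_1$, Lemma~\ref{lem:small} bounds the measure of these $r$ by $k^{-4n}$. There are at most $k^{3n}$ triples, so the Borel--Cantelli lemma applies.
\end{IEEEproof}

\begin{prop}\label{prop:ent}
For almost every parameter, $Z$ has zero topological entropy.
\end{prop}
\begin{IEEEproof}
Suppose that the entropy is $h>0$, and take $C_1$ from Lemma~\ref{lem:strip} with $\eta=h/2$. Let $m=C_2n$, where the integer $C_2\ge2$ is so large that the right side of~\eqref{eq:exch}, with $\ell=m$ and $\delta=0$, is at most $e^{-3C_1n}$ for large $n$. Fix $\epsilon>0$. For large $n$ and all $j\ge n$ we have $e^{hj}\le|\Lg_j(Z)|\le e^{(h+\epsilon)j}$.

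Write the words of $\Lg_{3m}(Z)$ as $yawby'$, where $a,b$ have length $n$, $w$ has length $m$, and $y,y'$ have length $m-n$. We count the ordered pairs of such words that differ at most in the block $b$. By the Cauchy--Schwarz inequality, their number is at least
\[
\frac{|\Lg_{3m}(Z)|^2}{|\Lg_{2m}(Z)|\,|\Lg_{m-n}(Z)|}\ge e^{3hm+hn-3\epsilon m}.
\]
By Lemma~\ref{lem:strip}, at most $e^{3(h+\epsilon)m+hn/2}$ pairs satisfy $|P^\alpha_b-P^\alpha_{b'}|\le\frac12e^{-C_1n}$. For the remaining pairs, fix $y,w,b,b',y'$, which can be done in at most $e^{3(h+\epsilon)m}$ ways. Any two admissible blocks $a$ give a rectangle in $Z$. By Lemma~\ref{lem:exch}, all the points $P^\beta_{\bar a}$ then lie in a strip of width $4e^{-2C_1n}/|\gamma|$. So there are at most $e^{hn/2}$ admissible blocks. Comparing the bounds gives $hn/2\le6\epsilon m+\log2$, which is false for small $\epsilon$ and large $n$.
\end{IEEEproof}

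For a scale $N$ we put, from now on,
\[
m=\lceil\log^2N\rceil,\qquad M=M(N)=m^2 .
\]
Arms are called \emph{proper} if they belong to $\Lg_m(Z)$, the last letters of $a,a'$ differ, and the first letters of $b,b'$ differ. The reduction to countably many low-entropy subshifts in the next proof is also used in~\cite{HKL}.

\begin{prop}\label{prop:sign}
For almost every parameter and all large $N$, the following holds. Let $M\le\ell\le N$, let $w$ have length $\ell$, and let the arms be proper. If $awb$ and $a'wb'$ occur in sequences along whose orbits $g\le r^{\ell+2m/3}$, then $X_\ell<0$. In particular, the whole rectangle cannot occur in such sequences.
\end{prop}
\begin{IEEEproof}
The right side of~\eqref{eq:exch} is less than $r^{m/2}$, so it suffices to show that $|X_\ell|>r^{m/2}$.

Fix $\ell$ and four arms whose inner letters differ as required. By Assumption~\ref{ass}, the product of the two differences in $X_\ell$ is a polynomial in $r$ whose constant term has modulus at least $c$. By Lemma~\ref{lem:small}, its modulus exceeds $r_+^{m/4}$ outside a set of $r$ of measure $Ce^{-cm}$. When it does, $|X_\ell|\le r^{m/2}$ holds on a set of $\gamma$ of measure at most $Cr_+^{m/4}$. So the bad subset of $\Pi$ has measure at most $Ce^{-c_0m}$, for a constant $c_0>0$.

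Now fix $j$ and a set ${\cal D}\subset\U^j$ with $|{\cal D}|\le e^{c_0j/8}$. At most $k^je^{c_0m/8}$ words of length $m$ have all their $j$-subwords in ${\cal D}$. Also $\ell\le e^{\sqrt m}$. The Borel--Cantelli lemma therefore gives the claim for all arms of this kind and all large $m$. There are countably many sets ${\cal D}$, and by Proposition~\ref{prop:ent} some $\Lg_j(Z)$ is one of them.
\end{IEEEproof}

\section{Main Results}\label{sec:main}

We now suppose that the parameter satisfies Proposition~\ref{prop:sign} and has an ergodic optimal measure $\mu$ that is not carried by a periodic orbit. Let $K\subset Z$ be the support of $\mu$, and put
\[
p(j)=|\Lg_j(K)|,\qquad s(j)=p(j+1)-p(j).
\]
We use the usual language of special words~\cite{Cas}. A word is \emph{right special} if it has at least two one-letter extensions to the right in $\Lg(K)$, and \emph{left special} is defined similarly. On either side, the number of special words of length $j$ lies between $s(j)/k$ and $s(j)$. The Rauzy graph $\G_j$ has vertex set $\Lg_j(K)$ and edge set $\Lg_{j+1}(K)$. It is strongly connected and is not a single cycle. We identify a closed walk with the periodic sequence that it spells.

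\subsection{Complexity of an Optimal Input}

A \emph{right fork} at scale $N$ is a pair $(w_0b,w_0b')$, where $w_0,b,b'$ have length $M$ and the first letters of $b,b'$ differ. A word $w$ \emph{carries} this fork if it ends with $w_0$ and $wb,wb'\in\Lg(K)$. Left forks are defined symmetrically. Every special word of length at least $M$ carries a fork.

\begin{lem}\label{lem:compl}
For large $N$, two words of length $N$ that carry the same right fork agree outside their first $m$ letters. Moreover,
\begin{equation}\label{eq:compl}
s(N)\le\log^{25}N,\qquad p(N)\le2N\log^{25}N .
\end{equation}
\end{lem}
\begin{IEEEproof}
If the first claim fails, take the longest common suffix of the two words as a middle. This gives a rectangle in $K$ with proper arms, contrary to Proposition~\ref{prop:sign}. Counting forks and initial blocks now gives
\[
s(N)\le k\,p(2M)^3\quad\text{for all large }N .
\]
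We apply this three times. The trivial bound $p(2M)\le k^{2M}$ yields $\log p(N)=O(\log^4N)$. Hence $\log p(2M)=O((\log\log N)^4)$, which yields $p(N)\le N^2$ for large $N$. Hence $s(N)\le k(2M)^6$, and~\eqref{eq:compl} follows.
\end{IEEEproof}

So few graphs are possible that they can be listed in advance. The count uses the relation between subword complexity and Lempel--Ziv compression~\cite{RRRS}.

\begin{lem}\label{lem:count}
There are families ${\mathfrak G}_N$ of graphs, independent of the parameter and of $\mu$, such that $\G_N\in{\mathfrak G}_N$ for large $N$. The family ${\mathfrak G}_N$ has at most $\exp(\log^{54}N)$ members. Together they have at most $\exp(\log^{54}N)$ simple cycles, each of length at most $N^2$.
\end{lem}
\begin{IEEEproof}
Put $\Sigma=\log^{26}N$. Consider a word of length at most $N^2$ with at most $\Sigma j$ distinct subwords of each length $j$. Parse it from left to right into phrases, each being the shortest word that does not also occur at an earlier starting position; the last phrase may be incomplete.

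Suppose that a phrase starts at $t$ and has length in $[j,2j)$. The $j$ windows of length $3j$ that start in $(t-j,t]$ contain it, so each is the first occurrence of its word. Different phrases of this size give different windows. Allowing for the two ends of the word, there are at most $3\Sigma+5$ such phrases. Thus there are $O(\Sigma\log N)$ phrases in all. A phrase is specified by an earlier position, a length and a last letter. So there are at most $\exp(C\log^{28}N)$ such words.

Call a path of $\G_N$ a \emph{branch} if it starts at a right special vertex and stops at the next one. By~\eqref{eq:compl}, $\G_N$ is the union of at most $2\log^{25}N$ branches. Each branch spells a word of $\Lg(K)$ of length at most $N+p(N)\le N^2$, and this word is of the kind just counted. Let ${\mathfrak G}_N$ consist of all strongly connected graphs with at most $N^2$ vertices that have such a description. A simple cycle is determined by the set of its branches, and the bounds follow.
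\end{IEEEproof}

\subsection{Rigidity of the Autocorrelation}

Every closed walk of $\G_N$ is optimal up to an exponentially small error. We show that such near ties are exact ties of autocorrelations. A related principle, for word frequencies under infinitely many perturbations, appears in~\cite{HKL}.

\begin{prop}\label{prop:tie}
For almost every parameter, every $\mu$ as above and all large $N$, each closed walk $z$ of $\G_N$ satisfies
\[
R_z(j)=R(j),\qquad0\le j\le N/2 .
\]
\end{prop}
\begin{IEEEproof}
Every window of length $N$ of $z$ is in $\Lg(Z)$. By Lemma~\ref{lem:slack},
\begin{equation}\label{eq:near}
J^*\le J(z)\le J^*+Cr^N .
\end{equation}
Let $z,z'$ be simple cycles of graphs in ${\mathfrak G}_N$ whose autocorrelations first differ at a lag $j\le N/2$. Then
\[
J(z)-J(z')=J_0+\re\big(\gamma\lambda^j\psi(\lambda)\big),
\]
where $J_0$ does not depend on the parameter and the power series $\psi$ has bounded coefficients. Both periods are at most $N^2$, so Assumption~\ref{ass} gives $|\psi(0)|\ge N^{-C}$. By Lemma~\ref{lem:small}, $|\psi(\lambda)|>r_+^{N/4}$ outside a set of $r$ of measure $C\exp(-cN/\log N)$. When this holds, $|J(z)-J(z')|\le Cr^N$ only on a set of $\gamma$ of measure at most $Cr_+^{N/4}$.

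By Lemma~\ref{lem:count}, these measures are summable over all pairs and all $N$. So, almost everywhere and for large $N$, all simple cycles of $\G_N$ have the same autocorrelation up to lag $N/2$. The edge frequencies of $\mu$, and those of any closed walk, are convex combinations of those of simple cycles.
\end{IEEEproof}

Call a parameter \emph{regular} if it satisfies Propositions~\ref{prop:sign} and~\ref{prop:tie}. We assume this from now on, and record two consequences for large $N$.

First, fix $j\le N/2$. The edge function $u_ju_0^T-R(j)$ sums to zero along every closed walk of $\G_N$. Hence there is a matrix-valued function $G$, depending only on the letters in $[0,N)$, such that
\begin{equation}\label{eq:cob}
u_ju_0^T-R(j)=G(Tu)-G(u),\qquad u\in K .
\end{equation}

Second,
\begin{equation}\label{eq:norep}
\text{no word of length $N$ recurs in $K$ at a distance $\tau\le N/2$.}
\end{equation}
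Indeed, such a recurrence gives a closed walk of period $\tau$. Then $R(\tau)=R(0)$, so $\int|u_\tau-u_0|^2d\mu=0$ and $\mu$ is periodic.

Let $\F(n)$ be the set of right and left forks at scale $N$ that are carried by some word of length $n$. This set decreases as $n$ grows. Define
\[
n_0=\lceil\log^{10}N\rceil,\qquad n_{i+1}=\lceil\exp(\log^{120}n_i)\rceil .
\]

\begin{lem}\label{lem:range}
(Stable Range) For large $N$ there is an index $i$ with $n_{i+1}\le N$ and $\F(n_i)=\F(n_{i+1})$.
\end{lem}
\begin{IEEEproof}
Put $\sigma=1+s(3M)$. We claim that a word $w$ of length at least $3M$ has at most $\sigma$ continuations of length $M$ on either side. In the tree of right continuations, label each branching node $wb$ by its last $3M$ letters. The label is right special and has at least as many extensions as the node. Nodes at the same depth have different labels. So do nodes at different depths, since otherwise the last $2M$ letters of $w$ would recur at a distance less than $M$, contrary to~\eqref{eq:norep}. The claim follows, and the left side is symmetric.

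Consequently, words of length $3M$ carry at most $\sigma^3$ right forks and at most $\sigma^3$ left forks. By Lemma~\ref{lem:compl} and the claim, at most $\sigma$ words of length $N$ carry a given right fork. Therefore
\[
1+s(N)\le(k+1)\big(1+s(3M(N))\big)^4
\]
for all large $N$. Apply this at $N_1=3M(N)$ and at $N_2=3M(N_1)$, and apply~\eqref{eq:compl} at $N_3=3M(N_2)$. The result is $\sigma\le C\log^{400}N_3$, where $\log N_3=O(\log\log\log\log N)$. Hence $|\F(n_0)|\le2\sigma^3=o(\log\log\log N)$. On the other hand, at least $c\log\log\log N$ indices satisfy $n_{i+1}\le N$. The set $\F$ cannot shrink at each of them.
\end{IEEEproof}

\subsection{Independence of the Frequency}

The next result is the central step. Across a stable range, the short words of an aperiodic optimum determine its long words, whatever the frequency $\omega$.

\begin{prop}\label{prop:indep}
Consider two regular parameters with the same $r$ and $\gamma$, and aperiodic ergodic optimal measures $\mu,\tilde\mu$ for them, with supports $K,\tilde K$. Let $N$ be large for both. Suppose that Lemma~\ref{lem:range} holds for both with the same index $i$, and put $n=n_i$, $N'=n_{i+1}$. If $K$ and $\tilde K$ have the same Rauzy graph of order $n^5$, then
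\[
\Lg_j(K)=\Lg_j(\tilde K)\quad\text{for all }j\le N'/4 .
\]
\end{prop}
\begin{IEEEproof}
A tilde marks the objects of the second parameter. Note that $M\le n^{1/2}$. We prove by induction on $L\le N'/2$ that $R(L)=\tilde R(L)$. For $L\le n^5/2$, this follows from Proposition~\ref{prop:tie} applied to the common graph. So let $L>n^5/2$, and assume that $R(j)=\tilde R(j)$ for $j<L$.

The induction step has five parts. We show that $\tilde K$ is nearly optimal for the first parameter, and use this to prolong common pasts. We deduce that the two languages agree almost up to length $L$. We then bound the denominators of $R(L)$ and $\tilde R(L)$, and finally show that these matrices are too close to be different.

\textbf{Step (i):} Let $z$ and $z'$ be simple cycles of $\tilde\G_{N'}$ and $\G_{N'}$, respectively. By Proposition~\ref{prop:tie}, their autocorrelations agree below lag $L$. So $J(z)-J(z')$ and $\tilde J(z)-\tilde J(z')$ are both within $Cr^L$ of the difference between the means of $f_0$. By~\eqref{eq:near},
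\[
\tilde J(z)\le\tilde J(z')+Cr^{N'},\qquad J(z')\le J^*+Cr^{N'} .
\]
Hence $J(z)\le J^*+Cr^L$. Since $g\ge0$ and the period is at most $N^2$, we have $g\le CN^2r^L$ along $z$. Every vertex of $\tilde\G_{N'}$ lies on a simple cycle, so
\begin{equation}\label{eq:slack}
g\le CN^2r^L\le r^{L-m/3}\quad\text{on }K\cup\tilde K .
\end{equation}

\textbf{Step (ii):} Let $u,u'$ agree on $[t_0,t)$ and differ at $t$, where $t-t_0\ge n$. Assume either that $u,u'\in K\cup\tilde K$ and $t-t_0\le L-m$, or that $u,u'\in K$ and $t-t_0\le N'$. We claim that there are $v,v'\in K$ with
\begin{equation}\label{eq:prolong}
\begin{aligned}
&v=v'\ \text{ on }[t-N',t),\\
&v=u\ \text{ and }\ v'=u'\ \text{ on }[t_0+m,t+M).
\end{aligned}
\end{equation}
The words of $u,u'$ on $[t-n,t+M)$ have length less than $n^5$, so they lie in $\Lg(K)$. Their fork at $t$ therefore belongs to $\F(n)=\F(N')$. This gives $v,v'\in K$ that agree on $[t-N',t)$ and match $u,u'$ on $[t-M,t+M)$.

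Suppose that $v$ and $u$ differ somewhere in $[t_0+m,t)$, and let $t_1$ be the last such time. Then $u,u',v,v'$ contain a rectangle with proper arms and middle on $(t_1,t)$. Its middle length is at least $M$ and less than $t-t_0$. This contradicts Proposition~\ref{prop:sign}, using~\eqref{eq:slack} in the first case and $K\subset Z$ in the second. So~\eqref{eq:prolong} holds. The same argument with left forks proves its mirror image.

\textbf{Step (iii):} We show by induction on $j$ that
\begin{equation}\label{eq:lang}
\Lg_j(\tilde K)\subset\Lg_j(K)\quad\text{for }j\le L-2m .
\end{equation}
This is given for $j\le n^5$. For larger $j$, let $u\in\tilde K$, and choose $u'\in K$ that agrees with $u$ on $[0,j-1)$. If they also agree at $j-1$, we are done. Otherwise~\eqref{eq:prolong} gives $v\in K$ that agrees with $u$ on $[m,j+m)$. If they also agree on $[0,m)$, we are done. Otherwise let $t_1\in[0,m)$ be the last time at which they differ. Apply the mirror image of~\eqref{eq:prolong} to $u,v$ on $(t_1,j+m)$, an interval of length at most $L-m$. It gives a point of $K$ that agrees with $u$ on $(t_1-M,j)\supset[0,j)$.

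\textbf{Step (iv):} Take $G$ from~\eqref{eq:cob} with order $N'$ and lag $L$. For $u,u'\in K$ put $\Delta_t(u,u')=G(T^tu)-G(T^tu')$. Then
\begin{equation}\label{eq:incr}
\Delta_{t+1}-\Delta_t=u_{t+L}u_t^T-u'_{t+L}u_t'^T
\end{equation}
is a bounded integer matrix, and $\Delta_t=0$ if $u,u'$ agree on $[t,t+N')$. Suppose that $u,u'$ agree on $[0,\ell)$. We claim:
\begin{enumerate}
\item[(a)] if $\ell\ge n$, then $\Delta_0$ is an integer matrix;
\item[(b)] if $\ell\ge L+m$, then $\Delta_0=0$;
\item[(c)] if $\ell\ge L-2m-1$, then $\|\Delta_0\|\le Cm$.
\end{enumerate}
All three are clear for $\ell\ge N'$. So we may assume that $\ell<N'$ and that $u,u'$ differ at $\ell$. Take $v,v'$ from~\eqref{eq:prolong}, and write
\[
\Delta_m(u,u')=\Delta_m(u,v)+\Delta_m(v,v')+\Delta_m(v',u').
\]
The two outer pairs agree on $[m,\ell+M)$, whose length exceeds $\ell$. For the middle pair, \eqref{eq:incr} gives $\Delta_t(v,v')=0$ when $\ell-N'\le t\le\ell-L$.

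Claim (a) now follows by downward induction on $\ell$, because all increments in~\eqref{eq:incr} are integer matrices. Claim (b) follows in the same way: here $m\le\ell-L$, so the middle term vanishes and $\Delta_0(u,u')=\Delta_m(u,u')$. For (c) we may assume that $\ell<L+m$. The outer terms vanish by (b), since $M\ge4m+1$. The middle term and $\Delta_0(u,u')-\Delta_m(u,u')$ are $O(m)$ by~\eqref{eq:incr}.

Some word of length $n$ recurs in $K$ at a distance $\tau\le p(n)\le n^2$. Sum~\eqref{eq:cob} between the two occurrences and apply (a). This shows that $\tau R(L)$ is an integer matrix. The same argument applies to $\tilde K$. Therefore
\begin{equation}\label{eq:gap}
R(L)=\tilde R(L)\quad\text{or}\quad\|R(L)-\tilde R(L)\|\ge n^{-4}.
\end{equation}

\textbf{Step (v):} Put $\ell=L-2m-1$, and let $u\in\tilde K$ be a generic point of $\tilde\mu$. By~\eqref{eq:lang}, for each $t$ there is $v^t\in K$ that agrees with $T^tu$ on $[0,\ell]$. Call $t$ \emph{good} if $v^t$ can be chosen to agree on $[0,L+m]$, and make such a choice whenever possible. By~\eqref{eq:cob},
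\begin{align*}
E_t&:=G(v^{t+1})-G(v^t)-u_{t+L}u_t^T+R(L)\\
&\phantom{:}=G(v^{t+1})-G(Tv^t)+v^t_L(v^t_0)^T-u_{t+L}u_t^T .
\end{align*}
Thus $\|E_t\|\le Cm$ by (c). If $t$ and $t+1$ are both good, then $E_t=0$ by (b).

A time $t$ is good unless some window of $u$ of length $\ell$, starting in $(t,t+3m+1]$, is right special for $K$. Each word of length $\ell$ has frequency at most $2/\ell$ in $u$, by~\eqref{eq:norep} for $\tilde K$. So the times that are not good have upper density at most $Cm\,s(\ell)/\ell$. The terms in $G$ telescope when $E_t$ is averaged over $t$. Since $\ell\ge n^5/4$, we obtain
\[
\|R(L)-\tilde R(L)\|\le CM\,\frac{\log^{25}\ell}{\ell}<n^{-4}.
\]
By~\eqref{eq:gap}, $R(L)=\tilde R(L)$, which completes the induction. The proposition follows from~\eqref{eq:lang} with $L=\lfloor N'/2\rfloor$, and from the same inclusion with the two parameters interchanged.
\end{IEEEproof}

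\subsection{Periodicity of the Optimal Inputs}

We can now answer Problem~\ref{pro}.

\begin{thm}\label{thm:main}
(Almost Sure Periodicity) Under Assumption~\ref{ass}, for Lebesgue almost every $(\gamma,\lambda)\in\C^2$ with $\rho<|\lambda|<1$, there is an integer $\tau\ge1$ such that every optimal measure is carried by sequences of period $\tau$. In particular, there are finitely many ergodic optimal measures, and each is carried by a periodic orbit.
\end{thm}
\begin{IEEEproof}
The parameters that have an aperiodic ergodic optimal measure form the projection of a Borel set, so they form a Lebesgue measurable set. Fix $r$ and $\gamma$. By Fubini's theorem, it suffices to show that the regular parameters of this kind give a null set of frequencies $\omega$. Choose one such measure for each of them. Let $\Omega_{N_0}$ be the set of these frequencies for which every $N\ge N_0$ is large in the sense of the preceding results. It is enough to show that each $\Omega_{N_0}$ is null.

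Take $N\ge N_0$. Divide $\Omega_{N_0}$ into classes according to the index $i$ of Lemma~\ref{lem:range} and the Rauzy graph of order $n_i^5$. Fix a class, and put $n=n_i$, $N'=n_{i+1}$ and $H=\lceil\log^{55}n\rceil$. By Proposition~\ref{prop:indep}, all members of the class have the same words up to length $N'/4$. We first find $H$ sign conditions that the whole class satisfies, and then measure the set on which they hold.

\textbf{Step (i):} Let $K$ belong to one member of the class, and let $j\ge n$. Take a shortest path in $\G_j$ from a left special vertex to a right special vertex. Only its first vertex is left special, and only its last vertex is right special. So it spells a word $w$ that is special on both sides and has length $\ell\in[j,j+p(j)]$. Some two occurrences of $w$ differ both in the preceding letter and in the following letter. They give words $awb,a'wb'\in\Lg(K)$ with proper arms.

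Starting from $\ell_0=n$ and using~\eqref{eq:compl}, choose $H$ such pairs of words, with middle lengths
\[
e^H\ell_{l-1}\le\ell_l\le e^{2H}\ell_{l-1},\qquad1\le l\le H .
\]
Then $\ell_H+2m\le2ne^{2H^2}\le N'/4$, so these words occur for every member of the class. By Proposition~\ref{prop:sign}, every frequency in the class satisfies
\begin{equation}\label{eq:phase}
\re\big(e^{\ii(\ell_l+1)\omega}\,\Phi_l(e^{\ii\omega})\big)<0,\qquad1\le l\le H .
\end{equation}
Here each $\Phi_l$ is a nonzero polynomial of degree less than $2m$, which is the same for the whole class.

\textbf{Step (ii):} Let $U_l$ be the subset of the circle on which the first $l$ inequalities in~\eqref{eq:phase} hold. The $l$th expression has at most $4\ell_l$ zeros, so $U_l$ has at most $8\ell_l$ boundary points. Cut the circle into $\ell_{l+1}+1$ equal arcs.

Each root of $\Phi_{l+1}$ contributes at most $2\pi$ to the total variation of its argument on the circle. Hence, on all but $Cm$ arcs, $\Phi_{l+1}$ has no zero and its argument varies by at most $\pi/2$. On such an arc, $(\ell_{l+1}+1)\omega$ makes a full turn, so the next inequality fails on at least a quarter of the arc. At most $16\ell_l$ arcs meet the boundary of $U_l$. Since $m\le\ell_l$,
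\[
|U_{l+1}|\le\tfrac34|U_l|+C\ell_l/\ell_{l+1}\le\tfrac34|U_l|+Ce^{-H}.
\]
The class therefore has outer measure at most $C(3/4)^H$.

By Lemma~\ref{lem:count}, at most $\exp(5^{54}\log^{54}n_i)$ classes have index $i$. For large $N$, their union has outer measure at most $1/n_i$. Summing over $i$ bounds the outer measure of $\Omega_{N_0}$ by $2/n_0$, which tends to zero as $N\to\infty$. So almost every parameter has only periodic ergodic optimal measures.

\textbf{Step (iii):} If two periodic sequences have different autocorrelations, then Assumption~\ref{ass} shows that their mean costs agree only on a null set of parameters. There are countably many such pairs. So, almost everywhere, all optimal periodic orbits have the same autocorrelation $R$. They then have the same least period, namely the least $\tau\ge1$ with $R(\tau)=R(0)$. The ergodic decomposition completes the proof.
\end{IEEEproof}

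\begin{rem}
The theorem does not assert that the optimal orbit is unique. For scalar inputs and a cost made of one-body and two-body terms, a periodic input and its time reversal have the same cost for all parameters.
\end{rem}

We return to the control problem.

\begin{cor}\label{cor:lq}
Fix $d\ge2$ and a finite set $\U\subset\Z^\nu$. Consider the data $(A,B,Q,S,W,q_x,q_u)$ of~\eqref{eq:plant} and~\eqref{eq:stage} for which $A$ is stable and its eigenvalues of largest modulus are not real. For Lebesgue almost all such data, one periodic input minimizes the long-run average cost from every initial state.
\end{cor}
\begin{IEEEproof}
Outside a null set, $A=\sum_i\lambda_i\xi_i\chi_i^T$ has distinct nonzero eigenvalues, with $\lambda_1=\bar\lambda_2=\lambda$ and $|\lambda_i|<|\lambda|$ for $i\ge3$. Let $\hat Q=\sum_{j\ge0}(A^T)^jQA^j$, and substitute the steady state $x=\sum_{j\ge1}A^{j-1}Bu_{-j}$ into $\varphi$. Under every invariant measure, the result has the same mean as
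\[
u_0^TW'u_0+q'^Tu_0+\sum_{j\ge1}\sum_i\lambda_i^j\,\alpha_i^Tu_0\,u_{-j}^T\beta_i ,
\]
where
\begin{align*}
\alpha_i&=2\lambda_i^{-1}(S+B^T\hat QA)\xi_i,&\beta_i&=B^T\chi_i,\\
W'&=W+B^T\hat QB,&q'&=q_u+B^T(I-A^T)^{-1}q_x .
\end{align*}
For fixed $Q$ and $q_x$, the eigenvalues, the eigendirections and $\alpha_i,\beta_i,W',q'$, subject to conjugate symmetry, are smooth local coordinates on the remaining data.

The terms $i=1,2$ give the series in~\eqref{eq:f} with $\gamma\alpha=2\alpha_1$ and $\beta=\beta_1$, except for its term $j=0$. That term is a quadratic form in $u_0$, and is absorbed by translating the coordinate $W'$. The other terms define a function $f_0$ that does not depend on $(\lambda,\alpha_1,\beta_1)$ and satisfies Assumption~\ref{ass} with some $\rho<|\lambda|$. By Theorem~\ref{thm:main}, Remark~\ref{rem:dio} and Fubini's theorem, almost all data have a periodic optimal measure.

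Finally, for any input and initial state, $x(t)$ approaches the steady state expression, and every limit of the empirical measures of the input is invariant. So the average cost is at least $J^*$, with equality for the periodic input just found.
\end{IEEEproof}

For Ising spins, the term $j=0$ in~\eqref{eq:f} is constant, and the theorem takes the following form.

\begin{cor}
Fix a field $\theta$ and couplings $I_j=O(\rho^j)$. For almost every amplitude $a$, phase $\phi$, frequency $\omega$ and rate $r\in(\rho,1)$, the Ising chain with field $\theta$ and couplings
\[
I_j+a\,r^j\cos(\omega j+\phi),\qquad j\ge1,
\]
has finitely many ergodic ground states, all periodic. Moreover, for almost every $(a,\phi,\omega,r)$, the ground state magnetization is rational for almost every field.
\end{cor}
\begin{IEEEproof}
Apply Theorem~\ref{thm:main} with $\U=\{-1,1\}$, $\gamma=ae^{\ii\phi}$ and $f_0(u)=-\theta u_0+\sum_jI_ju_0u_{-j}$. The last statement follows from Fubini's theorem, because the optimal cost is concave in $\theta$ and the magnetization is unique wherever it is differentiable.
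\end{IEEEproof}

\section{Discussion and Conclusions}\label{sec:con}

For a cost with a dominant damped oscillatory mode, we have shown that an aperiodic optimum occurs only on a null set of the four real parameters of that mode (Theorem~\ref{thm:main}). No structure is required of the faster part of the cost. As a result, almost every finite-alphabet linear quadratic problem with a dominant complex pole pair has an exactly optimal limit cycle (Corollary~\ref{cor:lq}). For such plants, a search over inputs of increasing period reaches the true optimum after finitely many periods.

The proof gives no bound on the optimal period, and so no stopping rule for this search. It also leaves open the case of a real dominant pole, where the sign conditions~\eqref{eq:phase} no longer oscillate with the parameter and a different final argument would be needed. Switched plants whose state matrix depends on the input are a further natural target.

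\end{document}
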